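\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\lE}{\mathbb E^{\log}}
\newcommand{\D}{\mathbb D}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\U}{\mathbb U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\st}{st}

\begin{document}
\title{Furstenberg systems of all bounded multiplicative functions}
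\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the form of all Furstenberg systems, for logarithmic averages, of an arbitrary multiplicative function with values in the unit disc. Each is the law of a pointwise product of three processes that are independent once the scale is fixed: a procyclic process, a random polynomial phase, and an i.i.d.\ process. We also settle the three conjectures of Frantzikinakis, Lema\'nczyk and de la Rue, both for Ces\`aro and for logarithmic averages. A non-trivial multiplicative function is pretentious exactly when it is completely deterministic. Every aperiodic one satisfies the Sarnak conjecture along a subsequence. On the other hand, an aperiodic one may correlate with a uniquely ergodic system of zero entropy. The proof of the structural result uses the recently obtained zero-free half-plane for Dirichlet $L$-functions.
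\end{abstract}
\maketitle

\section{Introduction}

Let $\U$ be the closed unit disc. We study \emph{multiplicative} functions $f\colon\N\to\U$, meaning that $f(1)=1$ and $f(mn)=f(m)f(n)$ for coprime $m,n$. The statistics of their values at consecutive integers are recorded by their Furstenberg systems. For logarithmic averages, Frantzikinakis and Host \cite{FH18,FH21} showed that the ergodic components of these systems are built from Bernoulli systems and inverse limits of nilsystems. Their theorem does not say which nilsystems occur.

Frantzikinakis, Lema\'nczyk and de la Rue \cite{FLR}, continuing \cite{GLR}, computed the systems in two cases. Pretentious functions give rational discrete spectrum. The MRT functions of Matom\"aki, Radziwi{\l}{\l} and Tao \cite{MRT15}, along suitable scales, give mixtures of unipotent maps of tori. Here we treat every $f$ along every sequence of scales. We summarize the results now and state them precisely in Section~\ref{S:results}.

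\smallskip
\emph{The general structure.} Theorem~\ref{T:main} shows that the two kinds of behavior found in \cite{FLR}, together with independent noise, account for all logarithmic Furstenberg systems. It also shows how the three combine. In the intermediate zone between pretentiousness and strong aperiodicity all three can be present at once. For the Liouville function only the noise survives, so the logarithmic Chowla conjecture is a special case. Of that conjecture, the cases of order two \cite{Tao16} and of odd order \cite{TT} were known, and order two has recently been obtained for Ces\`aro averages \cite{O2}.

\smallskip
\emph{Aperiodic functions.} Three conjectures in \cite{FLR} concern the randomness that follows from aperiodicity alone. We prove the first and the third (Theorem~\ref{T:13}) and disprove the second (Theorem~\ref{T:2}). For logarithmic averages we identify the exact obstruction to the second (Theorem~\ref{T:crit}).

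\smallskip
\emph{Short intervals.} The main analytic step is Theorem~\ref{T:local}. It describes the obstructions to Gowers uniformity on almost all intervals of length $(\log N)^\eta$, for every $\eta>0$. Higher uniformity was known for length $N^\eta$ \cite{MRTTZ}. For linear phases, Pilatte \cite{P} reached $\exp((\log N)^{2/5+\eta})$. Under GRH, Walsh \cite{W} reached $(\log N)^{\psi(N)}$ for any $\psi(N)\to\infty$, again for linear phases.

\subsection{Notation}
We write $e(t)=e^{2\pi it}$ and $\T=\R/\Z$, and $\|t\|_\T$ is the distance from $t$ to $\Z$. The profinite integers are denoted by $\widehat\Z$. The symbols $\E$ and $\lE$ denote averages with weights $1$ and $1/n$. The letter $p$ denotes a prime and $\chi$ a Dirichlet character. We put
\[
\D(f,g;N)^2=\sum_{p\le N}\frac{1-\Re f(p)\overline{g(p)}}{p}.
\]
A multiplicative $f$ is \emph{pretentious} if $\D(f,\chi n^{it};\infty)<\infty$ for some $\chi$ and $t$, and \emph{aperiodic} otherwise. It is \emph{trivial} if $\E_{n\le N}|f(n)|\to0$, or equivalently if $\sum_p(1-|f(p)|)/p=\infty$.

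Let $S$ be the shift on $\U^\Z$ and let $F_j$ be the $j$-th coordinate. A \emph{Furstenberg system} of a sequence $w$ along $(N_k)$ is given by the weak-star limit $\mu$ of $\E_{n\le N_k}\delta_{S^nw}$ (Ces\`aro averages) or of $\lE_{n\le N_k}\delta_{S^nw}$ (logarithmic averages). The sequence $w$ is \emph{completely deterministic} if all its Furstenberg systems have zero entropy, and \emph{ergodic} if they are all ergodic. Adding ``along $(N_k)$'' restricts this requirement to subsequences of $(N_k)$.

\section{Main results}\label{S:results}

\subsection{The structural result}
The \emph{random polynomial phase of degree $d\ge0$} is the process
\[
\omega_j=e\Big(\sum_{i=0}^d\theta_i\binom ji\Big),\qquad j\in\Z,
\]
where the $\theta_i$ are independent and uniform on $\T$. It generates the level $d$ unipotent system of \cite{FLR}. We call $f$ \emph{strongly aperiodic along $(N_k)$} if
\[
\min_{|t|\le N_k^C}\D(f,\chi n^{it};N_k)\to\infty\quad\text{for every $\chi$ and every $C$}.
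\]

\begin{theorem}\label{T:main}
Let $f\colon\N\to\U$ be multiplicative, and let $\mu$ be its Furstenberg system for logarithmic averages along $(N_k)$. There are a Borel function $\Phi\colon\widehat\Z\to\U$, a Borel family $(\nu_u)_{0<u<1}$ of probability measures on $\U$, and $c\ge0$, such that $\mu$ is the law of
\[
\big(\Phi(x+j)\cdot\omega_j\cdot\zeta_j\big)_{j\in\Z}.
\]
Here one first picks $u$ uniformly in $(0,1)$, and then picks independently:
\begin{enumerate}
\item $x\in\widehat\Z$ according to Haar measure;
\item $(\omega_j)$, which is either identically $1$ for all $u$, or the random polynomial phase of degree $\lfloor c/u\rfloor$ for all $u$;
\item independent variables $\zeta_j$ with law $\nu_u$.
\end{enumerate}
If $f$ is strongly aperiodic along $(N_k)$, one can take all $\nu_u$ to have mean zero.
\end{theorem}

\begin{remarks}
$\bullet$ The proof identifies the parameters. The variable $u$ is $\log n/\log N_k$. Pass to an ultrafilter limit in $k$, and let $r\ge1$ be least such that $\D(f^r,\chi n^{irt_k};N_k)$ is bounded for some $\chi$ and some $t_k=N_k^{O(1)}$. Then $c=\lim\log(2+|t_k|)/\log N_k$, and $\omega\equiv1$ when $t_k\log N_k$ is bounded. The function $\Phi$ is a normalized product of the local factors of $f(n)n^{-it_k}$, and $\nu_u$ is invariant under the $r$-th roots of unity. If there is no such $r$, then $\omega\equiv1$ and $\nu_u$ is rotation invariant.

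$\bullet$ The case $\Phi=\zeta=1$ is the system of \cite[Theorem~2.20]{FLR}. For the product of the M\"obius function and an MRT function, along the scales used there with $c\ge1/2$, all three factors are non-trivial.
\end{remarks}

Theorem~\ref{T:main} is proved in Section~\ref{S:structure}, using the results of Sections~\ref{S:rigid} and~\ref{S:local}.

\subsection{Applications of the structural result}

\begin{corollary}\label{C:pm}
An aperiodic multiplicative function $f\colon\N\to\{-1,1\}$ has a unique Furstenberg system for logarithmic averages, namely the $(\frac12,\frac12)$ Bernoulli shift.
\end{corollary}

The next result confirms Conjectures 1 and 3 of \cite{FLR}.

\begin{theorem}\label{T:13}
Let $f\colon\N\to\U$ be multiplicative. The following hold for Ces\`aro averages, and also for logarithmic averages.
\begin{enumerate}
\item If $f$ is non-trivial, then $f$ is completely deterministic if and only if it is pretentious.
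\item If $f$ is aperiodic, there is a sequence $N_k\to\infty$ such that $\E_{n\le N_k}f(n)w(n)\to0$ for every $w\colon\N\to\U$ that is completely deterministic along $(N_k)$.
\end{enumerate}
\end{theorem}

Conjecture 2 of \cite{FLR} predicts that no subsequence is needed in (2) when $w$ is ergodic. It is false.

\begin{theorem}\label{T:2}
There are an aperiodic completely multiplicative $f\colon\N\to\U$, and a sequence $w\colon\N\to\{-1,0,1\}$ generating a uniquely ergodic subshift of zero entropy, such that neither $\E_{n\le N}f(n)w(n)$ nor $\lE_{n\le N}f(n)w(n)$ tends to $0$.
\end{theorem}

\begin{theorem}\label{T:crit}
Let $f\colon\N\to\U$ be multiplicative and aperiodic. For logarithmic averages, the following are equivalent:
\begin{enumerate}
\item $\lE_{n\le N}f(n)w(n)\to0$ for every completely deterministic and ergodic $w\colon\N\to\U$.
\item In every Furstenberg system of $f$, the spectral measure of $F_0$ has no atom at a non-zero rational point of $\T$.
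\end{enumerate}
\end{theorem}

These four results are proved in Section~\ref{S:appl}.

\subsection{Open problems}
We do not obtain an analogue of Theorem~\ref{T:main} for Ces\`aro averages, and we do not answer the question in \cite{FLR} on divisibility of the Ces\`aro spectrum. All the results above except Theorem~\ref{T:2} use Theorem~\ref{T:zero}, which comes from a 2026 preprint. Any fixed zero-free half-plane would serve equally well. It would be interesting to use only classical zero-free regions.

\section{Background}

\subsection{Limit objects}
We fix a non-principal ultrafilter and work with the resulting internal numbers, sets and functions, as in \cite[Appendix~A]{GTZ}. Implied constants are standard, $a\approx b$ means that $a-b$ is infinitesimal, and $\st$ is the standard part. Degrees, nilmanifolds and continuous functions on them are always standard. So are Dirichlet characters, unless a modulus is specified.

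``Almost every'' and ``positive measure'' refer to Loeb measures, for which we use Keisler's Fubini theorem. A set of positive measure contains an internal set of positive measure. If a property involving unspecified standard constants holds on a set of positive measure, then by countable additivity it holds with fixed constants on a set of positive measure. We use these facts without comment.

\subsection{Primes and multiplicative functions}

\begin{theorem}[\cite{O1}]\label{T:zero}
No Dirichlet $L$-function has a zero in $\Re s>7/8$.
\end{theorem}

Let $Z$ be unbounded and $L=\log Z$. Perron's formula gives an absolute constant $A\ge10$ with the following property. If $L^A\le Q\le Z$, and both $|\tau|$ and the modulus of $\chi$ are at most $Z^{O(1)}$, then
\begin{equation}\label{E:primes}
\E_{Q<p\le2Q}\,\chi(p)p^{i\tau}=\one_{\chi\text{ principal}}\int y^{i\tau}\,d\pi_Q(y)+O(L^{-10}).
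\end{equation}
Here $\pi_Q$ is the probability measure on $[Q,2Q]$ proportional to $dy/\log y$.

We use the triangle inequality for $\D$, Hal\'asz's theorem, and the following consequence of the Vinogradov--Korobov region. For unbounded $N$ and $|t|\le N^{O(1)}$,
\begin{equation}\label{E:repel}
\D(1,\chi n^{it};N)=O(1)\iff\chi\text{ is principal and }t=O(1/\log N).
\end{equation}

\begin{theorem}[{\cite[Theorem~1.7 and Corollary~1.10]{MR2}}]\label{T:MR}
Let $g$ be an internal multiplicative function with values in $\U$, and let $H\le X^{1/2}$ be unbounded. For almost every $x\in[X,2X]$ the following holds. If $\D(g,n^{i\tau};X)=O(1)$ for some $|\tau|\le X$, then
\[
\E_{x<n\le x+H}\,g(n)\approx\frac1H\int_x^{x+H}y^{i\tau}dy\cdot\E_{X<n\le2X}\,g(n)n^{-i\tau}.
\]
If there is no such $\tau$, the left hand side is infinitesimal.
\end{theorem}

\subsection{Nilsequences}
Let $G/\Gamma$ be a nilmanifold, with $G$ connected and simply connected, and let $\mathfrak g_\Q$ be its rational Lie algebra. All polynomials have bounded degree and internal real coefficients. For a $\Q$-algebra $\mathcal R$ of polynomials, $G(\mathcal R)=\exp(\mathfrak g_\Q\otimes\mathcal R)$ is a group. A \emph{polynomial sequence} is the exponential of a polynomial with values in the Lie algebra. A \emph{nilsequence} is a function $F(g(n)\Gamma)$ with $F$ continuous and $g$ a polynomial sequence. It has \emph{degree at most $s$} if $g$ is adapted to a rational filtration of degree at most $s$.

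Let $R$ be the ring of quotients of internal integers by non-zero standard integers. For a cube $B$ with unbounded side $K$ and center $t_0$, let $\cS_B$ be the algebra of polynomials in $(t-t_0)/K$ with bounded coefficients. Elements of $G(\cS_B)$ vary slowly on $B$. If $\gamma\in G(R[t])$, then $\gamma(n)\Gamma$ has a standard period.

We call $g$ \emph{totally equidistributed} on $B$ if it is equidistributed on every subcube of comparable size, along every residue class of standard modulus. We use the following results of Green and Tao \cite{GT12}; see \cite[Appendix~D]{GTZ} for their limit form.
\begin{itemize}
\item $g$ is totally equidistributed on $B$ if and only if $\eta\circ g\notin\cS_B+R[t]$ for every non-trivial horizontal character $\eta\colon G\to\R$.
\item Every $g$ factors as $\epsilon g'\gamma$, where $\epsilon\in G(\cS_B)$, $\gamma\in G(R[t])$, and $g'$ is totally equidistributed in a connected rational subgroup. If $g$ is adapted to a given filtration, so are the factors.
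\end{itemize}
We also use the inverse theorem of Green, Tao and Ziegler \cite{GTZ}. It says that a bounded function on an interval with non-infinitesimal $U^{s+1}$ norm correlates with a nilsequence of degree at most $s$. Conversely, for such a nilsequence $\phi$ and $\delta>0$,
\begin{equation}\label{E:converse}
|\E\,w\overline\phi|\le\delta\,\E|w|+C\|w\|_{U^{s+1}}\quad\text{for all }w,
\end{equation}
where $C$ depends only on $\delta$, the filtered nilmanifold and $F$ (see \cite[Section~11]{GT10}).

\begin{lemma}\label{L:down}
Let $g$ be a polynomial sequence on a cube $B\subset\Z^d$ of unbounded side $K$. For all primes $p\le K^{1/3}$ outside a countable set, and all $a\in\Z^d$:
\begin{enumerate}
\item if $g$ is totally equidistributed on $B$, then $g(a+pn)$ is totally equidistributed on $(B-a)/p$;
\item $\E_{n\in B}\,\one_C(n)F(g(n)\Gamma)\,(p^d\one_{n\equiv a\,(p)}-1)\approx0$ for all continuous $F$ and convex $C$.
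\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails for $p$, then $\eta\circ g=\sigma+r$ for some non-trivial $\eta$, with $\sigma\in\cS_B$ and $r\in R[(t-a)/p]$. Suppose that the same $\eta$ arises for a second prime $p'$, with decomposition $\sigma'+r'$. By the Chinese remainder theorem we may use the same $a$. If $r-r'=\sigma'-\sigma$ had degree $j\ge1$, its leading coefficients would lie in $(pp')^{-j}R$ and be $O(K^{-j})$, which is impossible. So $r$ and $r'$ have the same non-constant coefficients. These must then lie in $R$, contradicting total equidistribution. Thus each $\eta$ excludes at most one prime.

For (2), factor $g=\epsilon g'\gamma$ and also exclude the standard primes. Split $B$ into small subcubes and residue classes on which $\epsilon$ is nearly constant and $\gamma\Gamma$ is constant. Then apply (1) to $g'$.
\end{proof}

\section{Preliminary results on dilation coherent families}\label{S:rigid}

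In this section we classify families of local polynomial sequences that are compatible with dilation by many primes. The equivalence relation below follows \cite{MRTTZ}. Lifting frequencies to a large modulus goes back to \cite{MRT20}. Lifting by one prime at a time, with the help of expansion, is an idea of Walsh \cite{W}.

\subsection{The setting}
Fix an unbounded $Z$ and put $L=\log Z$. A \emph{cell} is an interval $[e^{k/Z},e^{(k+1)/Z})$ with $k$ an integer. For $x/Z$ unbounded, let $\cS_x=\cS_I$, where $I$ is the cell containing $x$. Write
\[
g\sim_xg'\quad\text{if}\quad g\in G(\cS_x)\,g'\,G(R[t]).
\]
This is an equivalence relation, and $g\sim_{px}g'$ implies $g(pt)\sim_xg'(pt)$. Comparing leading coefficients shows that, for $j\ge0$,
\begin{equation}\label{E:deg}
\sigma\in\cS_x,\ \ r\in R[t],\ \ \deg(\sigma+r)\le j\quad\Longrightarrow\quad\deg\sigma,\ \deg r\le j.
\end{equation}
In particular $\cS_x\cap R[t]=\Q$. We also note that if $m,m'$ are coprime positive integers and $\varepsilon(m+m')<1$, then
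\begin{equation}\label{E:bez}
\|m\xi\|_\T,\ \|m'\xi\|_\T\le\varepsilon\quad\Longrightarrow\quad\|\xi\|_\T\le\varepsilon/m.
\end{equation}

For the rest of this section fix $Q\ge L^A$ and $Y$ with $Q^{10}\le Y/Z\le L^{O(1)}$. Let $\cQ$ be the set of primes in $(Q,2Q]$, with the uniform probability measure. On the positive reals we use the measure $dx/x$.

A \emph{step function} is an internal function that is constant on each of $Z^{O(1)}$ intervals partitioning its domain. A set $E\subset[Y,2Y]\times\cQ$ is \emph{large} if it has positive measure and $\one_E$ is a step function of the first variable. The relations we consider between step functions are countable unions of step conditions. So any such relation that holds with positive measure holds on a large set.

\begin{lemma}\label{L:mix}
Let $v\colon[Y,2Y]\to\U$ be a step function, extended by zero, and let $\chi$ have modulus $Z^{O(1)}$. Then
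\[
|\E_{p\in\cQ}\,\chi(p)v(y/p)|\le C\,\one_{\chi\text{ principal}}\|v\|_1+\varrho(y),
\]
where $C$ is absolute and $\|\varrho\|_2\le L^{-9}\|v\|_2+Z^{-K}$ for every standard $K$.
\end{lemma}

\begin{proof}
Take Fourier transforms in $\log y$ and apply \eqref{E:primes}. The main term is the convolution of $v$ with a bounded density. Since $\widehat v(\tau)\ll Z^{O(1)}/|\tau|$, the frequencies beyond a sufficiently large power of $Z$ contribute at most $Z^{-K}$.
\end{proof}

\subsection{Frequencies}

\begin{proposition}\label{P:freq}
Let $j\ge1$ be standard and $\delta=(Z/Y)^j$. Let $\alpha,\beta$ be real step functions such that $p^j\alpha(px)-\beta(x)\in R+O(\delta)$ for $(x,p)$ in a large set $E$. Then there are a real $T$ with $|T|\le Z^{O(1)}$ and a large $E'\subset E$ such that
\[
\alpha(y)\in Ty^{-j}+R+O((Z/y)^j)\qquad\text{for }y=px,\ (x,p)\in E'.
\]
\end{proposition}

\begin{proof}
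After multiplying by a standard integer, we may assume that $\|p^j\alpha(px)-\beta(x)\|_\T\ll\delta$ on $E$, and that $0\le\beta<1$.

An \emph{edge} from $x$ to $x'=xp/p'$ is a triple $\mathbf e=(x,p,p')$ with $(x,p),(x',p')\in E$. Reversing edges preserves their measure. Each edge determines an integer $k(\mathbf e)=O(Q^j)$ by
\begin{equation}\label{E:k}
p'^j\beta(x)-p^j\beta(x')=k(\mathbf e)+O(\delta Q^j).
\end{equation}
For a walk, let $b$ and $b'$ be the products of its primes $p$ and $p'$. A walk of bounded length $m$ from $x$ ends at $x^*=xb/b'$, and $\|b'^j\beta(x)-b^j\beta(x^*)\|_\T\ll\delta Q^{mj}$.

\smallskip
\emph{Step 1: many primes are within reach of nearly every vertex.} Put
\[
Vv(x)=\E_p\one_E(x,p)v(px),\qquad M=VV^*,\qquad E_q=\{x\colon(x,q)\in E\}.
\]
Thus $M$ is the adjacency operator of the edges. For a step function $|v|\le1$, Lemma~\ref{L:mix} gives
\begin{equation}\label{E:M}
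|Mv|\le C\|v\|_1+\varrho,\qquad\|\varrho\|_2\ll L^{-9}.
\end{equation}
On the Loeb space generated by the step functions, $M$ therefore maps $L^1$ boundedly to $L^\infty$. So it has a bounded kernel, and it is a compact positive semidefinite operator on $L^2$.

The vectors $M\one_{E_q}$, $q\in\cQ$, lie in a compact set. Their average $VV^*V1$ is non-zero because $V1\ne0$. Choose $v\neq0$ in the support of their distribution. Then $v\ge0$, and $v$ lies in the closure of the range of $M$, so $\langle M^2v,Mv\rangle>0$. Hence for some standard $\theta>0$ the edges inside $\{Mv\ge3\theta\}$ have positive measure.

Approximate $v$ closely by a step function $0\le v_0\le1$, and put $B=\{Mv_0\ge2\theta\}$. The edges inside $B$ have positive measure. For a positive proportion of $q$, the norm $\|M\one_{E_q}-v_0\|_1$ is less than $\theta/2C$. For these $q$, \eqref{E:M} gives
\begin{equation}\label{E:reach}
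M^2\one_{E_q}\ge\theta\quad\text{on $B$, outside a set of measure }O(L^{-18}).
\end{equation}

\smallskip
\emph{Step 2: the integers $k(\mathbf e)$ form a coboundary to a large modulus.} Consider $q\in\cQ$ and a walk of length five from $x_1\in E_q$ to $x_2=x_1b/b'\in E_q$. With $y=qx_1$, the number
\[
\xi=b'^j\alpha(y)-b^j\alpha(yb/b')
\]
satisfies $\|q^j\xi\|_\T\ll\delta Q^{5j}$. Now $\xi$ depends only on $y$ and on the ten primes of the walk. By \eqref{E:bez}, for given values of these, either $\|\xi\|_\T\ll\delta Q^{5j}$ or at most one $q$ is possible. Call the pair ($q$, walk) \emph{bad} if this bound fails or if $q$ is one of the ten primes. The bad pairs have measure $O(1/|\cQ|)$.

Partition $[Y,2Y]$ into $Z^{O(1)}$ intervals, called \emph{atoms}, each contained in a cell. We do this so that $\beta$, $\one_B$, and the set of walks of length two from $x$ are constant on atoms. We require the same of $\one_{E_q}(x^*)$ and $\alpha(qx^*)$ at the endpoints $x^*$ of these walks.

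For $q$ as in \eqref{E:reach}, and each atom on which $M^2\one_{E_q}\ge\theta$, choose independently and uniformly a walk of length two from $x$ to some $x^*=xb/b'\in E_q$. We have $\|b'^j\beta(x)-b^jq^j\alpha(qx^*)\|_\T\ll\delta Q^{2j}$. So if $q\nmid b'$, there is an integer $a_q(x)$ with
\begin{equation}\label{E:digit}
\Big\|b'^j\,\frac{\beta(x)-a_q(x)}{q^j}-b^j\alpha(qx^*)\Big\|_\T\ll\delta Q^j.
\end{equation}
In all other cases put $a_q(x)=0$.

Take an edge $\mathbf e$ inside $B$ with $p\ne p'$; its ends lie in different atoms. Attach the two walks chosen at its ends, with parameters $(b_1,b_1')$ and $(b_2,b_2')$. This gives a walk of length five. If it is not bad, then \eqref{E:k} and \eqref{E:digit} give
\[
\Big\|(b_1'b_2')^j\,\frac{k(\mathbf e)-p'^ja_q(x)+p^ja_q(x')}{q^j}\Big\|_\T\ll\|\xi\|_\T+\delta Q^{5j}\ll\delta Q^{5j}.
\]
Since $\delta\le Q^{-10j}$, it follows that $k(\mathbf e)\equiv p'^ja_q(x)-p^ja_q(x')\pmod{q^j}$.

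The walks of length five obtained in this way have density at most $\theta^{-2}$. So for some outcome of the random choices, the congruence fails on a set of edges inside $B$ of measure $O(L^{-9})$, on average over $q$. Keep the best $\lceil L^2\rceil$ primes $q$ and use the Chinese remainder theorem. We obtain a modulus $K\ge2^{L^2}$ and an integer function $a$, constant on atoms, with
\begin{equation}\label{E:cong}
k(\mathbf e)\equiv p'^ja(x)-p^ja(x')\pmod K
\end{equation}
for almost every edge inside $B$.

\smallskip
\emph{Step 3: they form a coboundary over the rationals.} Keep only the edges satisfying \eqref{E:cong}. Repeatedly delete the vertices having fewer than $\theta'|\cQ|^2$ edges, where $\theta'>0$ is small and standard. In the limit we get a graph with a positive measure of edges and with minimal degree at least $\theta'|\cQ|^2$.

For $\ell\le L$, each of its vertices $x$ starts at least $(\theta'|\cQ|^2/2)^\ell$ walks of length $\ell$ that use $2\ell$ distinct primes. Each ratio $b/b'$ arises at most $\ell!^2$ times, so there are at least $Q^\ell$ ratios. Take $\ell=O(L/\log Q)$ such that $Q^\ell$ exceeds the number of atoms. Then two walks with different ratios $b_1/b_1'$ and $b_2/b_2'$ end in the same atom. Let $a^*$ be the value of $a$ on that atom. Iterating \eqref{E:cong} gives
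\[
b_i'^j\,a(x)-b_i^j\,a^*\equiv k_i\pmod K,\qquad|k_i|\le Z^{O(1)},\qquad i=1,2.
\]
Eliminating $a^*$, we get $m(x)a(x)\equiv n(x)\pmod K$ for integers $m(x)\ne0$ and $n(x)$ of size $Z^{O(1)}$. We choose these constant on atoms and put $\rho=n/m$. For an edge of our graph,
\[
m(x)m(x')\big(k(\mathbf e)-p'^j\rho(x)+p^j\rho(x')\big)
\]
is an integer multiple of $K$ of size $Z^{O(1)}<K$. Hence
\begin{equation}\label{E:rho}
k(\mathbf e)=p'^j\rho(x)-p^j\rho(x').
\end{equation}

\smallskip
\emph{Step 4: expansion.} Write $\rho=h/d$ in lowest terms. Since $d(x)$ has $O(L)$ prime factors, for almost every edge $pp'$ is coprime to $d(x)d(x')$. For such an edge, \eqref{E:rho} gives
\[
d(x)=d(x')=d,\qquad h(x)p^{-j}\equiv h(x')p'^{-j}\pmod d.
\]
Put $\tau(x)=x^j(\beta(x)-\rho(x))$. By \eqref{E:k} and \eqref{E:rho}, $\tau(x)-\tau(x')=O(Z^j)$. Cut the real line into intervals $J$ whose length is a large standard multiple of $Z^j$. We can position them so that, for a positive measure of edges, $\tau(x)$ and $\tau(x')$ lie in the same $J$.

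Let $B_{d,J}=\{x\colon d(x)=d,\ \tau(x)\in J\}$. These sets consist of $Z^{O(1)}$ intervals in total. The measure of the remaining edges inside $B_{d,J}$ is at most
\[
\frac1{\varphi(d)}\sum_{\chi\bmod d}\int\Big|\E_p\,\overline\chi^{\,j}(p)\,\big(\chi(h)\one_{B_{d,J}}\big)(y/p)\Big|^2\frac{dy}y.
\]
By Lemma~\ref{L:mix} this is $O(\kappa(d)|B_{d,J}|^2)$, up to errors whose sum over $d,J$ is infinitesimal. Here $\kappa(d)$ is the proportion of $\chi\bmod d$ with $\chi^j$ principal, and $\kappa(d)\to0$ as $d\to\infty$.

So the classes with $\kappa(d)|B_{d,J}|<\varepsilon$ carry edges of total measure $O(\varepsilon)$, and only boundedly many other classes exist. Hence some $B_{d,J}$ with $d$ standard carries a positive measure of edges. Take $T\in J$. For such an edge with $p\ne p'$, and $y=px$, the number $\xi=d(\alpha(y)-Ty^{-j})$ satisfies $\|p^j\xi\|_\T,\|p'^j\xi\|_\T\ll\delta$. Now \eqref{E:bez} completes the proof.
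\end{proof}

\subsection{Polynomial sequences}
Let $y\mapsto g_y$ be a step function with values in polynomial sequences in $G$. We call it \emph{coherent on $E$} if
\[
g_{px}(pt)\sim_xg_{p'x}(p't)\quad\text{whenever }(x,p),(x,p')\in E.
\]

\begin{proposition}\label{P:coh}
Suppose that $(g_y)$ is coherent on a large set $E$. Then there are a large $E'\subset E$ and a polynomial sequence $g_*$, with coefficients of size $Z^{O(1)}$, such that
\[
g_y\sim_yg_*(t/y)\qquad\text{for }y=px,\ (x,p)\in E'.
\]
If $G=\R$ and all $g_y$ have degree at most $s$, then so does $g_*$.
\end{proposition}

\begin{proof}
For $g_*$ as in the statement, $g_*(t/y)\sim_yg_*(t/\bar y)$ whenever $|y/\bar y-1|\le Z^{-K}$ with $K$ a sufficiently large standard number. So we can treat $g_*(t/y)$ as a step function of $y$. Below, $\bar y$ denotes such a rounding of $y$.

First let $G=\R$. We induct on the degree bound $j$; constants are equivalent to $0$. Fix $p_0$ such that $\{(x,p)\in E\colon(x,p_0)\in E\}$ is large. Let $\alpha(y)$ be the coefficient of $t^j$ in $g_y$, and put $\beta(x)=p_0^j\alpha(p_0x)$. By \eqref{E:deg}, Proposition~\ref{P:freq} applies. On a large set it gives $\alpha(y)=T\bar y^{-j}+\rho_y+\varepsilon_y$, with $\rho_y\in R$ and $\varepsilon_y\ll(Z/y)^j$. The family
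\[
g_y(t)-T(t/\bar y)^j-\rho_yt^j-\varepsilon_y(t-\bar y)^j
\]
has degree less than $j$ and is coherent on that set. This completes the induction.

In general we induct on $\dim G$. Apply the inductive hypothesis to the quotient $\bar G$ by a one-dimensional rational central subgroup $C$. After shrinking $E$, we get $g_y\sim_yg_*(t/y)z_y(t)$, where $(z_y)$ is a step family with values in $C$. Fix $x$ and put $g=g_*(t/x)$. Each ratio $z=z_{px}(pt)z_{p'x}(p't)^{-1}$ then satisfies $gz=\epsilon g\gamma$ with $\epsilon\in G(\cS_x)$ and $\gamma\in G(R[t])$. The image $\bar\gamma$ belongs to the group
\[
\bar G(R[t])\cap\bar g^{-1}\bar G(\cS_x)\bar g.
\]
This group is countable, because its successive quotients along the lower central series have coordinates in $\cS_x\cap R[t]=\Q$. Moreover $\bar\gamma$ determines $\bar\epsilon$, and so it determines $z$ up to $\sim_x$ in $C$.

Thus for each $x$ the sequences $z_{px}(pt)$ fall into countably many classes in $C$. By Fubini there is $p_0$ such that $z_{px}(pt)\sim_xz_{p_0x}(p_0t)$ in $C$ on a large subset of $E$. So $(z_y)$ is coherent there, and the case $G=\R$ finishes the proof.
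\end{proof}

If the family is constant on cells, much more is true.

\begin{proposition}\label{P:arch}
Let $(g_y)$ be constant on cells and coherent on a large set $E$. Suppose that $g_y$ is totally equidistributed on its cell whenever $y=px$ with $(x,p)\in E$. Then $G$ is abelian. If $G=\R$ and $\deg g_y\le s$, then there is $T=O(Z^{s+1})$ such that, on a set of these cells of positive measure,
\[
g_y(t)\in T\log t+\cS_y+R[t]+O(1/Z).
\]
\end{proposition}

\begin{proof}
We use the variable $w$ defined by $t=ye^{w/Z}$, and consider only bounded $w$. Call a function \emph{tame} if it is a polynomial in $w$ and $e^{w/Z}$ with coefficients of size $Z^{O(1)}$. By Taylor expansion, up to $O(1/Z)$ a tame function is a polynomial in $w$, and also a polynomial in $e^{w/Z}$. Write $\Psi\simeq\Psi'$ if $\Psi-\Psi'$ is a constant plus a bounded function. A polynomial in $w$ is $\simeq0$ exactly when its non-constant coefficients are bounded.

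\smallskip
\emph{Claim. Let $\Psi$ be tame. Suppose that for a positive measure set of $y\asymp QY$ there is $r_y\in R[t]$ with $\Psi(w)\simeq r_y(ye^{w/Z})$. Then $\Psi\simeq0$.}

\smallskip
Otherwise $\Psi\simeq\sum_{i\le j}c_i(t/y-1)^i$ for some $j\ge1$, with $c_j/Z^j$ unbounded. By \eqref{E:deg}, there are standard $m,C\geq1$ such that $\|mc_jy^{-j}\|_\T\le C(Z/y)^j$ on a set of positive measure. But this inequality defines a set of measure $O((Z/Y)^j+Z^j/|c_j|)\approx0$. This proves the claim.

\smallskip
Take $g_*$ from Proposition~\ref{P:coh} and put $\tilde g(w)=g_*(e^{w/Z})$. The conclusion of that proposition holds at both $y$ and $ye^{-\tau/Z}$, with these points in the same cell, for a positive measure set of pairs $(y,\tau)$ with $\tau\in[0,1]$. So there is a set $\mathcal T\subset[0,1]$ of positive measure such that, for each $\tau\in\mathcal T$ and a positive measure set of $y$,
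\begin{equation}\label{E:shift}
\tilde g(w+\tau)=\epsilon(w)\,\tilde g(w)\,\gamma(ye^{w/Z}),\qquad\epsilon\text{ bounded},\quad\gamma\in G(R[t]).
\end{equation}

Let $\theta(w)\in\R^d$ be the horizontal part of $\tilde g(w)$, in rational coordinates. The claim gives $\theta(w+\tau)\simeq\theta(w)$. Take $\tau\in\mathcal T$ with $\tau\not\approx0$ and compare coefficients from the top down. We find that $\theta(w)\simeq\xi w$ for some vector $\xi$.

If $G=\R$, this is the stated formula with $T=Z\xi$. The bound on $T$ follows by considering the coefficient of $(v-1)^{s+1}$ in $g_*(v)-T\log v$.

Now suppose that $G$ is not abelian. Total equidistribution shows that
\begin{equation}\label{E:irr}
k\cdot\xi\ \text{ is unbounded for every non-zero }k\in\Q^d.
\end{equation}
Passing to a quotient, we may assume that $G$ is $2$-step, with group law
\[
(\theta,z)(\theta',z')=(\theta+\theta',\ z+z'+\tfrac12[\theta,\theta']).
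\]
Multiply $\tilde g$ on the left by a bounded tame function, and on the right by a constant in $G(R)$, so that it becomes $(\xi w,z(w))$ with $z$ tame. The form of \eqref{E:shift} is preserved.

The horizontal part of \eqref{E:shift} reads $\xi\tau=\bar\epsilon+\bar\gamma$. By \eqref{E:deg}, $\bar\gamma$ is constant. So $\bar\epsilon$ is a bounded constant in $\xi\tau+R^d$. For each $\tau$ there are only countably many such constants, so we may take $\bar\epsilon=\bar\epsilon(\tau)$ independent of $y$. The central part of \eqref{E:shift} and the claim now give
\[
z(w+\tau)-z(w)\simeq[\bar\epsilon(\tau),\xi]\,w.
\]
So the coefficients of $z$ of degree at least $3$ are bounded, and its quadratic coefficient $z_2$ satisfies $2z_2\tau=[\bar\epsilon(\tau),\xi]+O(1)$.

By \eqref{E:irr}, some coordinate of the linear map $[\,\cdot\,,\xi]$ has unbounded norm. Dividing by this norm, we get a non-zero standard linear form $\ell$ and a standard $\kappa$ with $\ell(\bar\epsilon(\tau))\approx\kappa\tau$ on $\mathcal T$. Hence for some standard $m\ge1$, and a positive measure set of $\tau$, the point $\st(\tau,m\xi\tau\bmod1)$ lies in the image of a hyperplane in $[0,1]\times\T^d$. That image is a null set. But by \eqref{E:irr} and Weyl's criterion, this point is uniformly distributed. This is a contradiction.
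\end{proof}

\section{Multiplicative functions on polylogarithmic intervals}\label{S:local}

\subsection{The statement}
We keep $Z$, $L$ and the cells. The \emph{level} of $n$ is $\log(n/Z)/\log L$, so a cell of level $l$ has length about $L^l$. Give the integer $n$ the mass $1/(n\log L)$. The integers with level in $[a,b]$ then have Loeb measure $b-a$.

Fix standard $s\ge1$ and $h>0$, and work in the $L^2$ space of the integers of bounded level at least $h$. An internal function is \emph{admissible} if it is supported on bounded levels and is bounded in every $L^r$ with $r$ standard. A \emph{cutoff} is a bounded admissible function that is constant on the pieces of a subdivision of each cell into boundedly many intervals.

Let $\cN$ be the span of the functions that equal $F(g_I(n)\Gamma)$ on each cell $I$ of an internal family and vanish elsewhere. Here the $g_I$ are adapted to a filtration of degree at most $s$, and neither the filtered nilmanifold nor $F$ depends on $I$. Let $\cH$ be the closure of $\cN$, and $\Pi$ the orthogonal projection onto $\cH$. The space $\cH$ contains all cutoffs. Since $\cN$ is an algebra closed under conjugation, $\Pi$ is a conditional expectation. The inverse theorem, together with truncation, shows that for admissible $v$
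\begin{equation}\label{E:unif}
\|v-\Pi v\|_{U^{s+1}(I)}=0\quad\text{for almost every cell }I.
\end{equation}

Let $\cA$ be the closed span of the functions
\begin{equation}\label{E:gen}
\beta(n)\,e(\alpha n)\,n^{iT(n)},
\end{equation}
where $\beta$ is a cutoff, $\alpha\in\Q$, and $T=O(Z^{s+1})$ is internal and constant on dyadic intervals. Taylor expansion shows that $\cA\subset\cH$. The projections onto $\cA$ and $\cH$ commute with multiplication by cutoffs.

\begin{theorem}\label{T:local}
Let $f$ be an internal multiplicative function with values in $\U$, and let $h'>2h$ be standard. Then $\Pi(f\one_{[2h,h']})\in\cA$, where the indicator refers to the level.
\end{theorem}

The difficulty is that Section~\ref{S:rigid} needs primes larger than $L^A$, and these may be far longer than the cells. We therefore raise the level by repeated convolution with small primes. This is an analogue of the passage from small to large primes in \cite{MR1}. Nothing is lost in doing so, because convolution acts on $\cH$ as a normal operator.

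\subsection{Convolution operators}
For standard $0<a<b$, let $\cP$ be the set of primes in $(L^a,L^b]$, with the measure $1/p$. Put
\[
Uv(n)=\sum_{p\in\cP,\ p\mid n}f(p)\,v(n/p),\qquad D\phi(n)=\sum_{p\in\cP}\frac{\overline{f(p)}}p\,\phi(pn),
\]
where $D\phi$ is restricted to levels at least $h$. The operator $U$ preserves admissibility. Let $\cH_l$ be the part of $\cH$ supported on levels at least $l$.

\begin{lemma}\label{L:D}
The map $D$ extends from $\cN$ to a bounded operator $\cH_{4b}\to\cH$. It sends elements of $\cA$ to $\cA$, and elements of $\cA^\perp$ to $\cA^\perp$. If $v$ is admissible and supported on levels at least $\max(h,4b)$, then $\Pi Uv=D^*\Pi v$.
\end{lemma}

\begin{proof}
Let $\phi\in\cN\cap\cH_{4b}$. By Lemma~\ref{L:down} and Fubini, $\|\phi(p\,\cdot)\|\le\|\phi\|$ for almost every $p$, so $D$ is bounded. Each $\phi(p\,\cdot)$ lies in $\cH$. An internal average of uniformly bounded members of a closed subspace lies in that subspace, by random sampling. So $D\phi\in\cH$, and in the same way $D$ preserves $\cA$.

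If $\psi$ is the function \eqref{E:gen}, then Lemma~\ref{L:down} gives $\langle D\phi,\psi\rangle=\langle\phi,\psi'\rangle$, where
\[
\psi'(n)=\sum_{p\in\cP}\frac{f(p)}p\,\beta(n/p)\,e(\alpha\bar pn)\,(n/p)^{iT(n/p)}
\]
and $\bar p$ is the inverse of $p$ modulo the denominator of $\alpha$. Since $\psi'\in\cA$, the operator $D$ preserves $\cA^\perp$. Finally, a change of variables gives $\langle Uv,\phi\rangle=\langle v,D\phi\rangle$.
\end{proof}

\begin{lemma}[Small primes]\label{L:normal}
If $b\le2^{-s-4}h$, then $D^*D\psi=DD^*\psi$ for all $\psi\in\cH_{h+b}$.
\end{lemma}

\begin{proof}
We may assume $\psi\in\cN$. Given $\varepsilon>0$, use \eqref{E:unif} to choose $\psi_0\in\cN$ within $\varepsilon$ of $D^*\psi=\Pi U\psi$, supported on the same range of levels, such that $w=U\psi-\psi_0$ has average $U^{s+1}(I)$ norm at most $\varepsilon$. Put $w_p=U(\psi(p\,\cdot))-\psi_0(p\,\cdot)$. We claim that
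\begin{equation}\label{E:same}
\|w_p\|_{U^{s+1}(I/p)}\approx\|w\|_{U^{s+1}(I)}\quad\text{for almost every pair }(I,p).
\end{equation}

Write
\[
w(n)=\sum_{q\in\cP\cup\{1\}}\one_{q\mid n}\,\psi_q(n),\qquad\psi_1=-\psi_0,\qquad\psi_q(n)=f(q)\psi(n/q)\quad(q\in\cP).
\]
Up to a negligible term, $w_p(n)$ is this sum evaluated at $pn$, with $q=p$ omitted. Expand the $2^{s+1}$-th powers of both norms. Each becomes a sum over tuples $(q_\omega)$ indexed by the vertices of a cube. For a given tuple, we sum over those cube parameters in $\Z^{s+2}$ for which $q_\omega$ divides the vertex $\omega$ for every $\omega$. On the left of \eqref{E:same} the parameters are also required to be multiples of $p$, and carry the weight $p^{s+2}$.

Split the parameters into residue classes modulo $\operatorname{lcm}(q_\omega)\le L^{h/8}$. On each class the summand is a nilsequence on each of boundedly many convex pieces of a cube of side at least $L^{h/2}\ge p^3$. By Lemma~\ref{L:down}, the restriction to multiples of $p$ changes its normalized sum only infinitesimally, except for countably many $p$. The total weight of the tuples and classes is bounded, by H\"older's inequality and the boundedness of the moments of $\sum_q\one_{q\mid n}$ on $I$. Fubini now gives \eqref{E:same}.

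For a fixed $\phi\in\cN$, it follows from \eqref{E:converse} and \eqref{E:same} that
\[
\langle D^*D\psi-D\psi_0,\phi\rangle=\st\sum_{p\in\cP}\frac{\overline{f(p)}}p\langle w_p,\phi\rangle
\]
tends to $0$ with $\varepsilon$. Since $D\psi_0\to DD^*\psi$, the lemma follows.
\end{proof}

\begin{lemma}[Large primes]\label{L:large}
If $a\ge A+1$ and $l=12b+h$, then $D\cH_l\subset\cA$. Consequently, $\Pi Uv\in\cA$ for every admissible $v$ supported on levels at least $l$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:D}, the first assertion implies that $D$ vanishes on $\cH_l\cap\cA^\perp$. This gives the second.

For the first, we observe that $\cH_l$ is spanned by elements of $\cA$ together with \emph{irreducible} functions. By these we mean functions equal to $\one_{P_I}(n)F(g_I(n)\Gamma)$ on an internal family of cells, where:
\begin{itemize}
\item $P_I\subset I$ is a progression of bounded difference;
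\item $G$ has one-dimensional center, and $F$ transforms under it by a non-trivial character;
\item every $g_I$ is totally equidistributed on $I$.
\end{itemize}
This follows by induction on $\dim G$. Expand $F$ in a Fourier series along the center. If a frequency has a kernel of positive dimension, pass to the quotient by its identity component. On the cells where $g_I$ is not totally equidistributed, factor $g_I$ and split $I$ into progressions, which also lowers the dimension. Only countably many cases arise. Dimension zero gives elements of $\cA$.

Let $\phi$ be irreducible with $D\phi\ne0$. We show that its restriction to some positive measure subfamily of its cells lies in $\cA$. By exhaustion, every irreducible function is then the sum of an element of $\cA$ and an element of $\ker D$, which proves the lemma.

Write $g_y=g_I$ for $y\in I$. Expanding $\|D\phi\|^2$ gives a positive measure set of $(x,p,q)$ for which $F(g_{px}(pn)\Gamma)$ and $F(g_{qx}(qn)\Gamma)$ correlate on a dense progression in the cell of $x$. By Lemma~\ref{L:down}, we may assume that both $g_{px}(pn)$ and $g_{qx}(qn)$ are totally equidistributed. Factor this pair in $G\times G$, and let $K$ be the resulting subgroup. Both projections of $K$ are onto.

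Hence $K\cap(G\times\{1\})$ is a connected normal subgroup of $G$. If it were non-trivial, it would contain the center. Integrating over the center would then show that there is no correlation. The same holds for the other factor. So $K$ is the graph of a rational automorphism $\vartheta$, and
\[
g_{px}(pt)\sim_x\vartheta\big(g_{qx}(qt)\big).
\]
Fix $\vartheta$, $q$, and a dyadic range $(Q,2Q]$ for $p$, keeping a set of positive measure. For a positive proportion of the dyadic ranges $[Y,2Y]$ for $x$, the family $(g_y)$ is then coherent on a large set. The hypotheses on $a$ and $l$ give $Q\ge L^A$ and $Y/Z\ge Q^{10}$.

By Proposition~\ref{P:arch}, $G$ is abelian. So $G=\R$, $F$ is a multiple of a character, and $\deg g_y\le s$. In each of these dyadic ranges, the same proposition shows that on a positive proportion of the cells $\phi$ is $n^{iT}$ times a periodic function times a function approximable by cutoffs. Here $T=O(Z^{s+1})$ depends only on the range. Fixing the constants on a positive proportion of the ranges gives the required subfamily.
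\end{proof}

\subsection{Proof of Theorem~\ref{T:local}}
Let $U,D$ be the operators attached to $\cP$, where $b\le2^{-s-4}h$ is small and $b/a$ is large. Let $\cP'$ be the set of primes in $(L^{A+1},L^{A'}]$, with $A'$ large. Split $\cP'$ into ranges $(L^{a_i},L^{a_{i+1}}]$ with $a_{i+1}-a_i$ small, and let $U_i$ be the corresponding operators. Put $v_i=f\one_{[2h-a_i,\,h'-a_i]}$.

Let $w_\cP(n)$ be the number of prime factors of $n$ in $\cP$. By multiplicativity, almost everywhere away from the two boundary levels,
\[
\sum_iUU_iv_i=f\,w_\cP\,w_{\cP'}\one_{[2h,h']}.
\]
The functions $w_\cP$ and $w_{\cP'}$ are concentrated about their large means. So $f\one_{[2h,h']}$ can be approximated in $L^2$ by multiples of such sums. It therefore suffices to show that $\Pi UU_iv_i\in\cA$.

Let $\psi$ be the component of $\Pi U_iv_i$ orthogonal to $\cA$. By Lemma~\ref{L:D}, we have to show that $D^*\psi=0$. The operators $U$ and $U_i$ are Dirichlet convolutions, so they commute. For large standard $\ell$, the function $U^\ell v_i$ is supported on arbitrarily high levels. Lemma~\ref{L:large} then gives
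\[
D^{*\ell}\,\Pi U_iv_i=\Pi U_i(U^\ell v_i)\in\cA,
\]
that is, $D^{*\ell}\psi=0$. If $\ell\ge2$, Lemma~\ref{L:normal} gives $\|DD^{*(\ell-1)}\psi\|=\|D^{*\ell}\psi\|=0$. Therefore
\[
\|D^{*(\ell-1)}\psi\|^2=\langle DD^{*(\ell-1)}\psi,\ D^{*(\ell-2)}\psi\rangle=0.
\]
Descending on $\ell$, we get $D^*\psi=0$. \qed

\section{Correlations and Furstenberg systems}\label{S:structure}

Let $N$ be the limit integer defined by $(N_k)$, and choose $n\le N$ with logarithmic weights. Put $u=\st(\log n/\log N)$, and let $x\in\widehat\Z$ record the residues of $n$. These two variables are independent and uniformly distributed.

Let $g$ be an internal multiplicative function with values in $\U$. Put $m_g(u,x)=\E(\st g\mid u,x)$. We call $g$ \emph{pretentious at $N$} if $\D(g,\chi n^{it};N)=O(1)$ for some $\chi$ and some $|t|\le N^{O(1)}$.

A bounded function is \emph{locally uniform} if the following holds for all standard $C$ and $0<a<b$. For almost every $n$, and almost every power of two $P\in[(\log N)^a,(\log N)^b]$, all its Gowers norms on $[n-CP,n+CP]$ are infinitesimal. This property ignores null sets, so it also makes sense for Loeb measurable functions.

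\subsection{One function at a time}

\begin{proposition}\label{P:one}
If $g$ is not pretentious at $N$, then $m_g=0$ and $g$ is locally uniform. If $\D(g,\chi;N)=O(1)$, then $g-m_g$ is locally uniform.
\end{proposition}

\begin{proof}
For $\alpha\in\Q$, the function $g(n)e(-\alpha n)$ is a finite linear combination of multiplicative functions $g'$, each agreeing with a character twist of $g$ at all but finitely many primes. By \eqref{E:repel}, in both cases of the proposition each $g'$ is of one of two types. Either $\D(g',1;N)=O(1)$, or $\D(g',n^{it};N)$ is unbounded for all $|t|\le N^{O(1)}$.

Put $M(X)=\E_{X<n\le2X}g'(n)$. We claim that
\begin{equation}\label{E:lip}
\st M(X)\ \text{ depends only on }\ u=\st(\log X/\log N),\quad\text{provided }u>0.
\end{equation}
For the second type, $M(X)\approx0$ by Hal\'asz's theorem. For the first type, the Tur\'an--Kubilius inequality and the prime number theorem give, for standard $0<a<b<u/2$,
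\[
M(X)=\frac1{\log(b/a)}\int_a^bM(XN^{-v})\,\frac{dv}v+O\big((\log(b/a))^{-1/2}\big).
\]
The integral changes only infinitesimally when $X$ is multiplied by $N^{o(1)}$. This proves \eqref{E:lip}. Hence the Fourier coefficient $\widehat m_g(u,\alpha)$ is the corresponding combination of the numbers $\st M(X)$. In particular $m_g=0$ in the first case.

Now take $Z$ with $\st(\log Z/\log N)=u>0$, and let $T=O(Z^{s+1})$. By Theorem~\ref{T:MR}, on almost every cell $I\subset[X,2X]$ of bounded non-infinitesimal level,
\[
\E_{n\in I}\,g'(n)n^{-iT}\approx M(X)\cdot\frac1{|I|}\int_Iy^{-iT}dy.
\]
Both sides are infinitesimal unless $T=O(Z)$ and $g'$ is of the first type. So the mean of $g(n)e(-\alpha n)n^{-iT}$ on $I$ is $\widehat m_g(u,\alpha)$ times the last factor. The case $g=1$ shows that the same is true with $m_g$ in place of $g$.

Thus $m_g$ is the projection of $g$ onto $\cA$. By Theorem~\ref{T:local} and \eqref{E:unif}, $g-m_g$ has vanishing $U^{s+1}$ norm on almost every cell of level in $[2h,h']$. The same then holds on almost every union of boundedly many consecutive cells, and on its subintervals of comparable length. Since $s,h,h'$ are arbitrary, the substitution $Z=n/P$ and Fubini finish the proof.
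\end{proof}

\subsection{The correlation formula}
Fix a non-trivial multiplicative $f$. Interpret negative powers by complex conjugation. Since $\sum(1-|f(p)|)/p<\infty$, the integers $m$ for which $f^m$ is pretentious at $N$ form a group $r\Z$, with $r\ge0$.

If $r\ge1$, choose $\chi$ and $t$ with $\D(f^r,\chi n^{irt};N)=O(1)$, and take $t=0$ if $t\log N$ is bounded. If $r=0$, take $t=0$ and $\chi=1$. Put
\[
c=\st\frac{\log(2+|t|)}{\log N},\qquad\tilde f(n)=f(n)n^{-it},\qquad g_{a,b}=\tilde f^{\,a}\,\overline{\tilde f}^{\,b},\qquad m_{a,b}=m_{g_{a,b}}.
\]
If $a-b\notin r\Z$, then $g_{a,b}$ is not pretentious at $N$. Otherwise it is at bounded distance from a power of $\chi$. So Proposition~\ref{P:one} applies to every $g_{a,b}$.

Fix distinct integers $n_1,\dots,n_\ell$ and exponents $a_j,b_j\ge0$, and put $k_j=a_j-b_j$. As in \cite{FLR}, let $i_0$ be the least $i\ge0$ with $\sum_jk_jn_j^i\neq0$, or $\infty$ if there is none. Define $\Omega(u)=1$ if $t=0$, and $\Omega(u)=\one_{i_0>c/u}$ if $t\ne0$.

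\begin{lemma}\label{L:vdc}
Let $\psi$ be continuous on $[0,1]\times\widehat\Z$, and let $p\le\log N$. Then
\[
\lE_{n\le N}\,\psi(u,x)\prod_j(n+pn_j)^{ik_jt}\approx\iint\psi(u,x)\,\Omega(u)\,dx\,du.
\]
\end{lemma}

\begin{proof}
We may assume $t\neq0$ and $i_0<\infty$, and restrict to one residue class of standard modulus. On $[X,2X]$, with $X=N^u$, the $m$-th derivative of the phase has size $\asymp\Lambda X^{-m}$ for each $m\ge1$, where
\[
\Lambda=|t|(p/X)^{i_0}=N^{c-ui_0+o(1)}.
\]
If $i_0>c/u$, the phase itself is $O(\Lambda)$, which is infinitesimal. If $i_0<c/u$, the van der Corput estimate \cite[Theorem~2.9]{GK} shows that the mean over $[X,2X]$ is infinitesimal. Up to a null set of $u$, only the case $i_0=c=0$ remains. Then the product is $\approx n^{ikt}$ with $k\neq0$, $|t|\le N^{o(1)}$ and $t\log N$ unbounded. The average is infinitesimal by the Riemann--Lebesgue lemma.
\end{proof}

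\begin{proposition}\label{P:corr}
Put $f_j=f^{a_j}\overline f^{\,b_j}$. Then
\[
\lE_{n\le N}\prod_jf_j(n+n_j)\approx\iint\Omega(u)\prod_jm_{a_j,b_j}(u,x+n_j)\,dx\,du.
\]
\end{proposition}

\begin{proof}
Call the two sides $C$ and $C^*$. Put
\[
c_p=\prod_jf_j(p),\qquad C(p)=\lE_{n\le N}\prod_jf_j(n+pn_j).
\]
For unbounded $p\le\log N$, multiplicativity gives $c_pC\approx\lE_{n\le N}\,p\one_{p\mid n}\prod_jf_j(n+pn_j)$. Let $\varepsilon>0$ be standard. By Lemma~\ref{L:entropy}, we have $c_pC=C(p)+O(\varepsilon)$ for all such $p\le(\log N)^{1/10}$ outside a set with bounded sum of reciprocals.

Choose a standard multiple $W$ of the modulus of $\chi$, such that each $m_{a_j,b_j}$ is within $\varepsilon$ in $L^1$ of a continuous $\U$-valued function of $u$ and $x\bmod W$. On almost all intervals of polylogarithmic length, $n^{ik_jt}$ is infinitesimally close to a polynomial phase of bounded degree. So Proposition~\ref{P:one} shows that $f_j-m_{a_j,b_j}n^{ik_jt}$ is locally uniform. By Lemmas~\ref{L:vN} and~\ref{L:vdc},
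\[
C(p)=C^*+O(\varepsilon)
\]
for almost every $p\equiv1\pmod W$ in $((\log N)^a,(\log N)^{1/10}]$. The sum of the reciprocals of these primes tends to infinity as the standard number $a$ tends to $0$.

We have $\sum_p(1-|c_p|)/p=O(1)$. If $C^*=0$, we can therefore choose $p$ with $|c_p|\ge1/2$ satisfying both estimates, and we get $C=O(\varepsilon)$. If $C^*\ne0$, then all $k_j$ lie in $r\Z$ and $t\sum_jk_j=0$. In this case $\sum_{p\le N,\,p\equiv1\,(W)}|1-c_p|^2/p=O(1)$. So we can choose $p$ with $c_p=1+O(\varepsilon)$, and we get $C=C^*+O(\varepsilon)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
If $f$ is trivial, take $\nu_u=\delta_0$. Otherwise let $\xi=\st\tilde f(n)$, and let $\nu(u,x)$ be its law given $(u,x)$. The moments of $\nu(u,x)$ are the functions $m_{a,b}$. Take $\omega\equiv1$ if $t=0$, and the random polynomial phase of degree $\lfloor c/u\rfloor$ otherwise. Then $\E(\prod_j\omega_{n_j}^{k_j}\mid u)=\Omega(u)$.

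So Proposition~\ref{P:corr} says that $\mu$ is the law of $(\omega_j\xi_j)_{j\in\Z}$, where, given $(u,x,\omega)$, the $\xi_j$ are independent with laws $\nu(u,x+j)$. It remains to show that $\nu(u,x)$ is the law of $\Phi(x)\zeta$, for a variable $\zeta$ whose law depends only on $u$.

Let $\rho$ be an independent random variable, uniform on the $r$-th roots of unity, or on the circle if $r=0$. Since $m_{a,b}=0$ for $a-b\notin r\Z$, the variables $\xi$ and $\rho\xi$ have the same conditional law. Let $q$ be the modulus of $\chi$. Choose $\kappa$ on $(\Z/q\Z)^\times$ with $\kappa^r=\chi$, taking $\kappa=1$ if $r=0$.

For standard $y\ge q$, write $n=n_yn'$, where $n_y$ is the part of $n$ composed of primes up to $y$. Almost surely, $n_y$ and $n'\bmod q$ are functions of $x_{\le y}=(x_p)_{p\le y}$. We have $\rho\xi=\Phi_y\zeta_y$, where
\[
\Phi_y=\st\tilde f(n_y)\,\kappa(n'),\qquad\zeta_y=\rho\,\st\tilde f(n')\,\overline{\kappa(n')}.
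\]

The law $\nu_{u,y}$ of $\zeta_y$ given $(u,x_{\le y})$ depends only on $u$. Indeed, its moments vanish unless $a-b\in r\Z$. The remaining moments are means of multiplicative functions at bounded distance from $1$. They are taken over $n'$ in a reduced residue class, to a modulus whose prime factors are exactly the primes up to $y$. By Hal\'asz's theorem only the principal character contributes to such a mean. By \eqref{E:lip}, the change of scale by $n_y$ has no effect.

Suppose $r\ge1$. For $y'>y$ we have $\Phi_{y'}^r=\Phi_y^r\prod_{y<p\le y'}\gamma_p$, where $\gamma_p=\st\tilde f(p^v)^r\,\overline\chi(p^v)$ and $p^v\,\|\,n$. The $\gamma_p$ are independent, and $\sum_p(1-|\E\gamma_p|)<\infty$ because $\D(\tilde f^r,\chi;N)=O(1)$. Rotate each $\gamma_p$ so that its mean is non-negative. The tail products then tend to $1$ in $L^2$. So, after multiplying $\Phi_y$ and $\zeta_y$ by inverse constants of modulus one, $\Phi_y^r$ converges in $L^2$ to $\Phi^r$ for some Borel function $\Phi(x)$. If $r=0$, let $\Phi$ be the decreasing limit of $|\Phi_y|$.

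Along a subsequence, the measures $du\,d\nu_{u,y}$ converge weakly to a measure $du\,d\nu_u$. Let $y\to\infty$ in the identity
\[
\E(\xi^a\bar\xi^b\mid u,x_{\le y})=\Phi_y^a\,\overline\Phi_y^{\,b}\int z^a\bar z^b\,d\nu_{u,y}.
\]
By martingale convergence, $\nu(u,x)$ is the law of $\Phi(x)\zeta$ with $\zeta$ distributed according to $\nu_u$. Finally, if $f$ is strongly aperiodic along $(N_k)$, then $r\ne1$, and so $\nu_u$ has mean zero. \qed

\section{Applications}\label{S:appl}

If $f$ is strongly aperiodic along $(N_k)$, then Theorem~\ref{T:main} gives
\begin{equation}\label{E:mart}
\E_\mu(F_0\mid F_j,\ j\ne0)=0.
\end{equation}

\subsection{Proof of Corollary~\ref{C:pm}}
Suppose that $\D(f,\chi n^{it};N)=O(1)$ for some unbounded $N$ and some $|t|\le N^{O(1)}$. Squaring and using \eqref{E:repel} gives $t=O(1/\log N)$. Then $\D(f,\chi;N)=O(1)$, contrary to aperiodicity. So $f$ is strongly aperiodic along every sequence. Now \eqref{E:mart} says that the $F_j$ are independent fair signs. \qed

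\subsection{Proof of Theorem~\ref{T:13}}
Pretentious functions are completely deterministic by \cite[Theorem~2.7]{FLR}. So let $f$ be aperiodic.

We first show, by an argument going back to Elliott, that $f$ is strongly aperiodic along some sequence. If not, there is $C$ with the following property. For all large $j$, with $M_j=2^{2^j}$, we have $\D(f,\chi_jn^{it_j};M_j)\le C$ for some primitive $\chi_j$ of conductor at most $C$ and some $|t_j|\le M_j^C$. By \eqref{E:repel}, $\chi_j$ is eventually equal to a fixed $\chi$, and $t_{j+1}-t_j=O(2^{-j})$. So $t_j=t+O(1/\log M_j)$ for some real $t$. Then $\D(f,\chi n^{it};M_j)$ is bounded, a contradiction.

Thus $f$ has a logarithmic Furstenberg system $\mu$, along some $(N_k)$, that satisfies \eqref{E:mart}. Let $G=F_0G'$, where $G'$ is a monomial in the $F_j$ and $\overline{F_j}$ with $j\ne0$. By \eqref{E:mart}, $G$ is orthogonal to $G\circ S^m$ for all large $|m|$. Partial summation gives, for every $M$,
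\[
\limsup_{k\to\infty}\lE_{N\le N_k}\big|\E_{n\le N}G(S^nf)\big|\le\int\big|\E_{m\le M}\,G\circ S^m\big|\,d\mu.
\]
The right hand side tends to $0$ as $M\to\infty$. There are countably many $G$, so we can find $N_k'\to\infty$ such that $\E_{n\le N_k'}G(S^nf)\to0$ for all of them. Every Ces\`aro Furstenberg system along a subsequence of $(N_k')$ then satisfies \eqref{E:mart} as well.

The Pinsker algebra is contained in $\sigma(F_j,\,j\ge1)$. So in any system satisfying \eqref{E:mart}, $F_0$ is orthogonal to it. If $f$ is non-trivial, then $F_0\ne0$, so the entropy is positive. This proves (1). Any joining of a system with a zero entropy system is relatively independent over the Pinsker factor of the first (see \cite{AKLR}). This proves (2), along $(N_k')$ for Ces\`aro averages and along $(N_k)$ for logarithmic averages. \qed

\subsection{Proof of Theorem~\ref{T:2}}
Let $f_0$ be an MRT function. It is completely multiplicative and aperiodic. Moreover, there are integers $s_m\to\infty$ with $s_{m+1}>s_m^2$ such that $|f_0(n)-n^{is_m}|$ has Ces\`aro and logarithmic mean $o(1)$ on $[1,s_m^2]$; see \cite[Theorem~2.17 and Lemma~8.1]{FLR}.

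Let $\chi$ be the non-principal character modulo $4$. Then $f=\chi f_0$ is aperiodic. Put $w=\chi\kappa$, where $\kappa(n)$ is the sign of $\cos(s_m\log n)$ for $s_m^{3/2}<n\le s_m^2$, and $\kappa(n)=1$ for all other $n$.

The gaps between the sign changes of $\kappa$ tend to infinity, and $-\chi$ is a shift of $\chi$. So the only invariant measure on the orbit closure of $w$ is the one on the periodic orbit of $\chi$. Hence this subshift is uniquely ergodic and has zero entropy.

On $(s_m^{3/2},s_m^2]$, the function $\Re(fw)$ equals $\one_{n\text{ odd}}|\cos(s_m\log n)|$, up to an error that is small on average. Therefore
\[
\Re\,\E_{n\le s_m^2}f(n)w(n)\to\frac1\pi,\qquad\Re\sum_{s_m^{3/2}<n\le s_m^2}\frac{f(n)w(n)}n=\Big(\frac1{2\pi}+o(1)\Big)\log s_m.
\]
So neither average tends to $0$. \qed

\subsection{Proof of Theorem~\ref{T:crit}}
Suppose that (2) fails along $(N_k)$, with an atom at a reduced fraction $\alpha=a/q$, $q\ge2$. By the mean ergodic theorem there is $\delta>0$ such that, for all large $J$,
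\[
\lim_{k\to\infty}\lE_{n\le N_k}\big|\E_{j\le J}f(n+j)e(-\alpha j)\big|>\delta.
\]
Pass to a sparse subsequence. We can then partition $\N$ into intervals $I$, with lengths tending to infinity, such that $z_I=\E_{n\in I}f(n)e(-\alpha n)$ has logarithmic mean modulus at least $\delta$ along $(N_k)$. Along a further subsequence, one of $|\Re z_I|$ and $|\Im z_I|$ has mean at least $\delta/2$; say the first.

Choose $q$-th roots of unity $\kappa_I$ with $\Re(\kappa_Iz_I)\ge|\Re z_I|/2$, and put $w(n)=\kappa_Ie(-\alpha n)$ on $I$. Then $w$ is generic for a periodic orbit and correlates with $f$. So (1) fails.

Now assume (2). Consider a joining of a Furstenberg system of $f$ with an ergodic zero entropy system $Y$. Lift it to the model of Theorem~\ref{T:main}, with the $\zeta_j$ generated from $u$ and a Bernoulli process. That process is independent of the zero entropy system generated by $(u,x,\omega)$ and $Y$. So in correlations with $Y$ we may replace $F_0$ by
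\[
F=\Phi(x)\,\omega_0\int z\,d\nu_u.
\]

On the set where $\omega_j$ does not depend on $j$, the function $F$ has rational discrete spectrum. By (2) it is invariant there, and hence independent of $Y$.

On the remaining set, consider an ergodic component of the joining. The process $\omega$ is then an ergodic distal system whose eigenvalues are generated by its leading coefficient $\theta_d$. Every eigenvalue of an ergodic joining of $\widehat\Z$ with $Y$ has a non-zero power that is an eigenvalue of $Y$. So for all but countably many $\theta_d$, the two systems share no non-trivial eigenvalue, and are therefore disjoint. Since $\omega_0$ has mean zero, this set contributes nothing.

Hence $F_0$ is uncorrelated with $Y$. Since $f$ is aperiodic, $\int F_0\,d\mu=0$, and (1) follows. \qed

\appendix
\section{Averages over primes}

The first lemma is Tao's entropy decrement argument \cite{Tao16}, in the polylogarithmic range used in \cite[Proposition~1.7]{MRTTZ}. In both lemmas, $f_1,\dots,f_\ell$ are internal functions with values in $\U$, and $n_1,\dots,n_\ell$ are distinct standard integers.

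\begin{lemma}\label{L:entropy}
For standard $\varepsilon>0$, the primes $p\le(\log N)^{1/10}$ with
\[
\Big|\lE_{n\le N}(p\one_{p\mid n}-1)\prod_jf_j(n+pn_j)\Big|>\varepsilon
\]
have bounded sum of reciprocals.
\end{lemma}

\begin{proof}
After decreasing $\varepsilon$, we may assume that the $f_j$ take values in a fixed finite set and that $0\le n_j<K$. For $2^m\le2(\log N)^{1/10}$, let $X_m=(f_j(n+i))_{j\le\ell,\,1\le i\le K2^m}$. Let $Y_m$ list the residues of $n$ modulo the primes in $(2^{m-1},2^m]$.

Up to an error $O(2^m/\log N)$ in total variation, $Y_{\le m}$ is uniform and the law of $n$ is invariant under translation by $K2^m$. These errors change the entropies below by $O(1)$. By subadditivity,
\[
H(X_{m+1}\mid Y_{\le m})\le2H(X_m\mid Y_{<m})-2I_m+O(1),\qquad I_m=I(X_m;Y_m\mid Y_{<m}).
\]
Dividing by $2^{m+1}$ and summing, we get $\sum_m2^{-m}I_m=O(1)$.

Suppose that $(2^{m-1},2^m]$ contains $B_m$ exceptional primes. For suitable $c_p$ of modulus one, the real part of
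\[
\sum_{p\text{ exceptional}}c_p\,\E_{i\le2^m}(p\one_{p\mid n+i}-1)\prod_jf_j(n+i+pn_j)
\]
has mean $\gg\varepsilon B_m$. This sum is a function of $(X_m,Y_m)$. For fixed $X_m$ and uniform $Y_m$, its terms are independent, bounded and centered. The conditional law of $Y_m$ given $(X_m,Y_{<m})$ has mean relative entropy $I_m+O(1)$ with respect to the uniform law. So Hoeffding's lemma and the entropy inequality give $(\varepsilon B_m)^2\ll B_m(I_m+1)$. Hence $\sum_m2^{-m}B_m=O(1)$.
\end{proof}

\begin{lemma}\label{L:vN}
Let $0<a<b$ be standard. If some $f_j$ is locally uniform, then $\lE_{n\le N}\prod_jf_j(n+pn_j)\approx0$ for almost every prime $p\in((\log N)^a,(\log N)^b]$.
\end{lemma}

\begin{proof}
For a pair $(n,P)$, put $C(d)=|\E_{i\le P}\prod_jf_j(n+i+dn_j)|^2$. For almost every pair, the generalized von Neumann inequality gives $\E_{d\le2P}C(d)\approx0$.

Expanding the square shows that $C$ is an average of correlation sequences of the same shape. Let $W=\prod_{p\le w}p$. For $(b',W)=1$ put $\Lambda_{b'}(d)=\frac{\varphi(W)}W\Lambda(Wd+b')$. The generalized von Neumann inequality bounds $\E_{d\le2P/W}(\Lambda_{b'}(d)-1)C(Wd+b')$ in terms of $\|\Lambda_{b'}-1\|_{U^{\ell+1}}$, uniformly in $W$. By \cite{GT10,GTM,GTZ}, this norm tends to $0$ as the standard parameter $w$ grows, uniformly in $b'$. Since $C\ge0$, it follows that $\E_{P<p\le2P}C(p)\approx0$. Now average over $n$.
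\end{proof}

\end{document}
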